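\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LA}{\mathcal{A}}
\newcommand{\LE}{\mathcal{E}}
\newcommand{\LF}{\mathcal{F}}
\newcommand{\LG}{\mathcal{G}}
\newcommand{\LH}{\mathcal{H}}
\newcommand{\LS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\textsc{Trace}}

\begin{document}

\title{Deciding Critical Percolation Crossings\\ Faster than the Exploration Path}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider critical site percolation on an $n\times n$ rhombus of the triangular lattice. One can decide whether there is a left-right crossing by following an interface, which reads $n^{7/4+o(1)}$ sites on average. Whether the exponent $7/4$ can be lowered was left open by Schramm and Steif and by Peres, Schramm, Sheffield and Wilson. We prove that it can. For some $\eps>0$, we construct a randomized algorithm which is always correct and reads each site with probability $O(n^{-1/4-\eps})$. The algorithm recognizes six-arm events from the successive crossings of one interface, before the last crossing has been explored, and uses them to skip parts of the interface at every scale.
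\end{abstract}

%%%%%
\section{Introduction}
%%%%%
Percolation goes back to the work of Broadbent and Hammersley in 1957. We consider its critical version on the triangular lattice: the sites are black or white, independently, each with probability $1/2$. We identify the lattice with $\Z^2$, with edges in the directions $(1,0)$, $(0,1)$ and $(1,-1)$. Let $R_n=[0,n]^2$. The \emph{crossing event} is the event that a black path in $R_n$ joins the left side to the right side.

An \emph{algorithm} reads the colors of the sites one at a time. The next site may depend on the colors already read and, if the algorithm is randomized, on independent randomness. All algorithms in this paper return the correct answer for every coloring. The \emph{cost} of an algorithm is the expected number of sites that it reads. Its \emph{revealment} is the maximum, over sites $v$, of the probability that $v$ is read.

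Benjamini, Kalai and Schramm \cite{BKS} used an exploration algorithm to prove that the crossing event is noise sensitive. Schramm and Steif \cite{SS} showed that small revealment controls the Fourier spectrum. By following interfaces from a random boundary point, they decided the crossing event with revealment $n^{-1/4+o(1)}$, and so with cost $n^{7/4+o(1)}$. Here $1/4$ is the two-arm exponent. In the other direction, an inequality of O'Donnell and Servedio \cite{OS} shows that the cost is at least $n^{3/2+o(1)}$; see \cite{PSSW}. The problem of narrowing this gap is discussed in \cite{SS,PSSW,GS}. Simulations of random-turn Hex in \cite{PSSW} suggest that the interface is not optimal, but to our knowledge no exponent below $7/4$ has been proved.

In this paper we show that the interface is not optimal, either for the cost or for the revealment.

\begin{theorem}\label{thm::cost}
There exists $\eps>0$ such that, for every $n$, some deterministic algorithm with cost $O(n^{7/4-\eps})$ determines which pairs of sites of $\partial R_n$ are joined by a monochromatic path in $R_n$. In particular, it decides the crossing event.
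\end{theorem}

\begin{theorem}\label{thm::revealment}
There exists $\eps>0$ such that, for every $n$, some randomized algorithm with revealment $O(n^{-1/4-\eps})$ decides the crossing event of $R_n$.
\end{theorem}

We encode arm events as in Wu \cite{Wu}. There they are described by the stopping times $\tau_1<\sigma_1<\tau_2<\sigma_2<\cdots$ at which a single interface alternately reaches a small ball and a distant set, and the later crossings are analyzed given the earlier ones. An algorithm which follows the interface can observe these times. At time $\sigma_2$ it may find that the interface is enclosed by its own past, with the ball as the only way out. A third visit is then certain, so a six-arm event is known to occur before it has been explored. The algorithm inspects a neighborhood of the ball. If only one piece of interface can make the third visit, it resumes from that piece and never reads the return journey.

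\begin{remark}
Here is why the inspection pays for itself. Suppose the ball is $L$ times smaller than the enclosed region. The inspection is carried out with probability of order at most the six-arm probability, and it succeeds with probability of the same order. Its price is about $L^{-7/4}$ times the saving. For large $L$ we gain a fixed factor, and the work in the proof is to show that these factors multiply over the scales. The resulting $\eps$ is very small and we do not compute it.
\end{remark}

\smallbreak
\noindent\textbf{Relation to previous works.}

Besides the stopping times, we borrow from \cite{Wu} one step of our main estimate, Proposition~\ref{prop::decay}: make the estimate at scales where the geometry is good, and show that the geometry is rarely bad at many scales. In \cite{Wu} this is done for SLE. We do it on the lattice, with the arm separation of Kesten \cite{Kesten} in the form given by Nolin \cite{Nolin}. SLE enters only through the values of the arm exponents, which for percolation are due to Smirnov and Werner \cite{SW}.

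The idea of gaining a power from rare shortcuts at all scales is due to Damron, Hanson and Sosoe \cite{DHS}. They proved that the shortest crossing is polynomially shorter than the lowest one, using a large deviation bound conditional on three arms, of which Proposition~\ref{prop::decay} is a two-arm analog. Their shortcuts are chosen with knowledge of the whole configuration. Ours have to be found, and the search, including every failed attempt, has to be paid for. For the recursive majority function, it is known that the natural evaluation algorithm can be improved by a power; see \cite{JKS}. The random starting point in Section~\ref{sec::revealment} is taken from \cite{SS}.

\medbreak
We do not determine the optimal exponent, and we do not improve the lower bound $3/2$. Our results also give no bound on the length of random-turn Hex, which corresponds to a different algorithm.

%%%%%
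\section{Preliminaries on Percolation}
%%%%%
\noindent\textbf{Notation.} We write $f\lesssim g$ if $f/g$ is at most an absolute constant, and $f\asymp g$ if $f\lesssim g\lesssim f$. These constants never depend on the parameter $L$ of Section~\ref{sec::cost}, whereas the constants in $O(\cdot)$ may. Distances are in the supremum norm, and $\Lambda_r(x)=x+[-r,r]^2$. The region between two nested squares is called an annulus.

\medbreak
\noindent\textbf{Interfaces.}
In each triangle whose vertices are not all of one color, join the midpoints of the two bichromatic edges. These segments form disjoint simple curves, the \emph{interfaces}, which we orient with black on the left. An interface never meets a monochromatic path. A \emph{strand} of a lattice square $Q$ is an arc of an interface with both ends on $\partial Q$ and otherwise in the interior of $Q$. It starts at an \emph{entrance} edge and ends at an \emph{exit} edge. The colors on $\partial Q$ determine the set of entrances.

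A \emph{crossing} of an annulus is an arc of an interface which joins its two boundaries and meets them only at its ends. An \emph{arm} is a self-avoiding monochromatic path with the same property. The number of crossings is even, and there are at least $2j$ of them if and only if there are $2j$ disjoint arms of alternating colors.

\medbreak
\noindent\textbf{Arm events.}
Let $\LA_{2j}(x;r,R)$ be the event that there are $2j$ alternating arms between $\partial\Lambda_r(x)$ and $\partial\Lambda_R(x)$. Denote its probability by $\pi_{2j}(r,R)$, with $\pi_{2j}(r,r)=1$.

\begin{lemma}\label{lem::arms}
\cite{SW}, \cite[Sections 4 and 5]{Nolin}.
There exists $r_0$ such that, for $j\le 4$ and $r_0\le r\le r'\le R$,
\begin{equation}\label{eqn::qm}
\pi_{2j}(r,R)\asymp\pi_{2j}(r,r')\,\pi_{2j}(r',R),\qquad \pi_{2j}(r,2r)\asymp 1.
\end{equation}
For each $\delta>0$, with constants depending on $\delta$,
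\begin{equation}\label{eqn::exponents}
(r/R)^{\alpha_{2j}+\delta}\lesssim\pi_{2j}(r,R)\lesssim (r/R)^{\alpha_{2j}-\delta},\qquad \alpha_{2j}=\frac{4j^2-1}{12}.
\end{equation}
The same bounds hold with exponent $1/3$ for one arm in a lattice half-plane, with the annulus centered on the boundary line.
\end{lemma}
We will use $\alpha_2=1/4$, $\alpha_6=35/12$ and $\alpha_8=21/4$.

\medbreak
\noindent\textbf{Separation and gluing.}
Suppose an arm ends at a site $z$ on a boundary of radius $\rho$ of an annulus, and let $\eta>0$ be small. Attach a rectangle to that boundary, outside the annulus, with base of length $2\eta\rho$ centered at $z$ and with height $\sqrt\eta\rho$. A \emph{fence} is a path of the color of the arm which joins the two long sides of this rectangle within it, together with a path of that color joining it to the arm in $\Lambda_{\sqrt\eta\rho}(z)$. A family of arms is \emph{$\eta$-separated} on that boundary if each arm has a fence, and the endpoints are at distance at least $10\sqrt\eta\rho$ from each other and from the corners. (The numerical factor, here $10$, plays no role in the proofs of the next lemma.)

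\begin{lemma}\label{lem::separation}
\cite{Kesten}, \cite[Section 4]{Nolin}.
\begin{enumerate}
\item Fix disjoint closed intervals $I_1,\dots,I_{2j}$ of $\partial[-1,1]^2$, in cyclic order and avoiding the corners, and fix $\eta$ small enough. Consider the event that there are $2j$ alternating arms between $\partial\Lambda_r(0)$ and $\partial\Lambda_R(0)$, which are $\eta$-separated on both boundaries, the $i$-th arm joining $rI_i$ to $RI_i$. For $r$ large and $R\ge 2r$, its probability is at least a constant times $\pi_{2j}(r,R)$.
\item For each $p>0$ there exists $\eta\in(0,10^{-4})$ such that, for all large $\rho$, the following event $\LE(x,\rho)$ has probability at least $1-p$. For any black arm and any white arm from $\partial\Lambda_{\rho/2}(x)$ to $\partial\Lambda_\rho(x)$, there are a black arm and a white arm with the same starting sites which are $\eta$-separated on $\partial\Lambda_\rho(x)$.
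\end{enumerate}
\end{lemma}
The event $\LE(x,\rho)$ depends only on the sites at distance between $\rho/2$ and $2\rho$ from $x$.

\begin{lemma}\label{lem::fkg}
\cite{Kesten}, \cite[Section 4]{Nolin}.
Let $V,V^+,V^-$ be disjoint finite sets of sites. Let $B$ and $B'$ be increasing (in black) and depend on $V\cup V^+$ and on $V^+$ respectively. Let $W$ and $W'$ be decreasing and depend on $V\cup V^-$ and on $V^-$ respectively. Then
\[\PP[B\cap W\cap B'\cap W']\ge\PP[B\cap W]\,\PP[B']\,\PP[W'].\]
\end{lemma}

We apply this lemma in the usual way. Call an interval of a boundary of radius $\rho$ \emph{short} if its length is at most $\eta\rho/2$. Suppose an arm with a fence ends in a given short interval. Take a corridor of width $\eta\rho/2$ which leaves that interval perpendicularly and runs straight for a length $\sqrt\eta\rho$. Any path of the same color along this corridor meets the fence. By the RSW theorem and the FKG inequality, a path of a given color along a corridor has probability bounded below in terms of the ratio of length to width. The same holds for connected unions of boundedly many corridors.

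%%%%%
\section{Proof of Theorem \ref{thm::cost}}\label{sec::cost}
%%%%%
We first define a recursive procedure which finds the exit of a strand from its entrance. We then describe an event which prevents the procedure from visiting a given region, and use it to bound the cost.

\subsection{Definitions and Statements}\label{subsec::definitions}

The construction has two integer parameters. The first is an absolute constant $M\ge2$, chosen in Lemma~\ref{lem::gluing}. The second, $L\ge 1000M$, is a large multiple of $40$, chosen last.

Set $s_k=L^{k+1}$ for $k\ge0$ and fix $u\in\Z^2$. The \emph{blocks of level $k$} are the squares $u+s_k(z+[0,1]^2)$ with $z\in\Z^2$. A block $Q$ of level $k\ge1$ consists of $L^2$ blocks of level $k-1$, its \emph{sub-blocks}. Let $o$ be its center, and put $s=s_{k-1}$ and $\ell=s_k/20$, so that $Q=\Lambda_{10\ell}(o)$. Define
\[C=\Lambda_s(o),\qquad P=\Lambda_{Ms}(o),\qquad D=\Lambda_\ell(o),\qquad Z=o+[4\ell,5\ell]\times[-\ell,\ell].\]
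All four sets are unions of sub-blocks. We have $C\subset P\subset D$ and $Z\cap D=\emptyset$, and $Z$ contains a fraction $1/200$ of the sub-blocks. We write $P(Q)$ and $Z(Q)$ when the block needs to be specified.

A strand of $P$ is \emph{deep} if it enters $C$. A \emph{crosscut} is a simple arc with two distinct ends on $\partial C$ and otherwise in the open annulus between $C$ and $Q$. It cuts off from this annulus a Jordan domain, its \emph{pocket}, bounded by the crosscut and by an arc of $\partial C$, its \emph{base}.

\medbreak
\noindent\textbf{The procedure.}
Let $Q$ be a block of level $k$, let $e$ be an entrance of $Q$, and let $\gamma$ be the strand of $Q$ which starts at $e$. The procedure $\Tr(Q,e)$ returns the exit of $\gamma$. If $k=0$, it reads all the sites of $Q$.

If $k\ge1$, it follows $\gamma$ from one sub-block to the next by calling $\Tr$ on each in turn. We refer to these as \emph{ordinary calls}. Set $\sigma_0=0$. For $j=1,2$, let $\tau_j$ be the first time after $\sigma_{j-1}$ that $\gamma$ enters $C$, and let $\sigma_j$ be the first time after $\tau_j$ that $\gamma$ leaves $D$. If $\sigma_2$ is reached, the part of $\gamma$ from its last visit to $C$ before $\sigma_1$ until time $\tau_2$ is a crosscut. We say that $\gamma$ is \emph{trapped} if $\gamma(\sigma_2)$ lies in the pocket of this crosscut. In that case the procedure does the following at time $\sigma_2$.
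\begin{itemize}
\item \emph{Probe.} For each sub-block of $P$, read its boundary and call $\Tr$ on each of its entrances. By concatenating the results, list the deep strands of $P$.
\item \emph{Jump.} If exactly one deep strand has not been traversed by $\gamma$ before time $\sigma_2$, move directly to its entrance.
\end{itemize}
In all cases the procedure then continues with ordinary calls until it reaches $\partial Q$.

\begin{lemma}\label{lem::correct}
The procedure is well defined, reads only sites of $Q$, and returns the exit of $\gamma$. If it makes a probe in $Q$, then $\LA_6(o;s,\ell)$ occurs.
\end{lemma}
\begin{proof}
We argue by induction on the level. The ordinary calls give the points at which $\gamma$ crosses the boundaries of the sub-blocks. A family of disjoint arcs in a square is determined by the pairs of endpoints, up to a homeomorphism fixing the boundary. So the procedure knows whether $\gamma$ is trapped.

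Suppose that it is. Since $\gamma$ is simple and ends on $\partial Q$, it must leave the pocket through the base, and so enter $C$ again. As $\gamma(\sigma_2)\notin P$, it does so along a deep strand which it has not yet traversed. Hence a jump always leads to a later point of $\gamma$. Moreover, $\gamma$ crosses the annulus between $C$ and $D$ at least three times in each direction, which gives six alternating arms.
\end{proof}

\noindent\textbf{Shields.}
For a block $Q$ of level at least $1$, let $\LS(Q)$ be the event that the following three conditions hold.
\begin{itemize}
\item[(S1)] There are six disjoint arms $\lambda_0,\dots,\lambda_5$ from $\partial C$ to $\partial D$, in counterclockwise order, black for even indices and white for odd indices. There are no eight alternating arms from $\partial C$ to $\partial P$.
\item[(S2)] A white path in $D$ joins $\lambda_1$ to $\lambda_3$, and a black path in $D$ joins $\lambda_4$ to $\lambda_0$.
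\item[(S3)] Let $z_i$ be the end of $\lambda_i$ on $\partial C$. There is a white crosscut $\omega$ whose base is the counterclockwise arc from $z_5$ to $z_1$ and whose pocket contains $Z$. There is a black crosscut $\beta$ whose base is the counterclockwise arc from $z_4$ to $z_2$.
\end{itemize}
Note that the pocket of $\beta$ contains the pocket of $\omega$, and that $\LS(Q)$ depends only on the sites of $Q\setminus Z$.

\begin{lemma}\label{lem::shield}
On $\LS(Q)$, for every entrance $e$, the procedure $\Tr(Q,e)$ makes no call on a sub-block contained in $Z$.
\end{lemma}
\begin{proof}
For $1\le j\le6$, there is a crossing $\iota_j$ from $\partial C$ to $\partial D$ between $\lambda_{j-1}$ and $\lambda_j$ (where $\lambda_6=\lambda_0$) which has the black one of these two arms on its left. Thus $\iota_1,\iota_3,\iota_5$ are oriented inwards and $\iota_2,\iota_4,\iota_6$ outwards. The innermost part of each $\iota_j$ is a crossing between $\partial C$ and $\partial P$, and by (S1) there is no other such crossing.

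Each deep strand begins with an inward crossing between $\partial P$ and $\partial C$ and ends with an outward one. So there are exactly three deep strands. Prolonged along the $\iota_j$, they become three strands of $D$. These cannot meet the paths in (S2). Therefore they join
\[\iota_3\text{ to }\iota_2,\qquad \iota_5\text{ to }\iota_6,\qquad \iota_1\text{ to }\iota_4.\]

The interface which leaves $C$ along $\iota_6$ stays in the pocket of $\omega$ until it returns to $C$. It must return along $\iota_1$, the only inward crossing ending on the base of $\omega$. Likewise, the interface which leaves $C$ along $\iota_2$ stays between $\omega$ and $\beta$, and returns along $\iota_5$. This second excursion is a crosscut whose pocket contains that of $\omega$.

Now let $\gamma$ be a strand of $Q$. If it does not enter $C$, then it does not enter the pocket of $\omega$, and there is nothing to prove. Otherwise it first reaches $C$ along $\iota_3$, since $\iota_1$ and $\iota_5$ end excursions from $C$. It then traverses
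\[\iota_3,\ \iota_2,\ \iota_5,\ \iota_6,\ \iota_1,\ \iota_4\]
in this order. The points $\gamma(\sigma_1)$ and $\gamma(\sigma_2)$ are the outer ends of $\iota_2$ and $\iota_6$. Hence $\gamma$ is trapped, exactly one deep strand has not been traversed, and the procedure jumps to it. Outside $D$, the strand $\gamma$ lies in the pocket of $\omega$ only between the outer ends of $\iota_6$ and $\iota_1$, and this part is skipped. Finally, the probe only involves sub-blocks of $P$.
\end{proof}

The first proposition says that shields are hard to avoid, even on a two-arm event.

\begin{proposition}\label{prop::decay}
For a suitable $M$ and all large $L$, the following holds. Let $x$ be a site and let $L\le r<R$. Let $Q^1,\dots,Q^N$ be blocks of distinct levels at least $1$, with side lengths in $[320r,R/2]$, such that $x\in Z(Q^j)$ for every $j$. Then
\[\PP\Big[\LA_2(x;r,R)\setminus\bigcup_{j=1}^N\LS(Q^j)\Big]\le 2\,(1-L^{-3})^N\,\pi_2(r,R).\]
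\end{proposition}

For a block $Q$, let $U(Q)$ be the set of sites which are read by $\Tr(Q,e)$ for at least one entrance $e$. It is a function of the colors in $Q$.

\begin{proposition}\label{prop::block}
For $M$ as above and $L$ large enough, there exists $\eps\in(0,1/20]$ such that, for every $K\ge0$ and every block $Q$ of level $K$,
\[\E|U(Q)|=O\big(s_K^{7/4-\eps}\big).\]
\end{proposition}

We prove these propositions in Sections~\ref{subsec::decay} and~\ref{subsec::block}. Theorem~\ref{thm::cost} is deduced at the end of Section~\ref{subsec::block}.

\subsection{Proof of Proposition \ref{prop::decay}}\label{subsec::decay}

Let $p>0$ be a small absolute constant, specified after \eqref{eqn::bad} below, and let $\LE(x,\rho)$ be the corresponding event of Lemma~\ref{lem::separation}. Let $\LF(x,\rho)$ be the $\sigma$-field generated by the colors in $\Lambda_\rho(x)$. Define
\[\LG(x,\rho)=\big\{\PP[\LE(x,\rho)\mid\LF(x,\rho)]\ge1/2\big\}.\]
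This event depends only on the sites at distance between $\rho/2$ and $\rho$ from $x$. By Markov's inequality, its complement has probability at most $2p$.

\begin{lemma}\label{lem::gluing}
There exist $M$ and $c_0>0$, depending only on $p$, such that the following holds for all large $L$. Let $Q$ be a block of level at least $1$, let $x\in Z$ be a site, and set $\rho=\ell/4$. Suppose $L\le r\le\rho/4$ and $R\ge40\ell$. Then, on $\LG(x,\rho)\cap\LA_2(x;r,\rho)$,
\[\PP\big[\LA_2(x;r,R)\cap\LS(Q)\mid\LF(x,\rho)\big]\ge c_0\,\pi_6(s,\ell)\,\pi_2(20\ell,R).\]
\end{lemma}
\begin{proof}
Fix a coloring of $\Lambda_\rho(x)$ which belongs to $\LG(x,\rho)\cap\LA_2(x;r,\rho)$. All probabilities in this proof are conditional on it. The constants $c>0$ depend only on $p$, and not on $M$ or $L$. We use coordinates in which $o=0$, and we set
\[y_0=(1,0),\quad y_1=(\tfrac12,1),\quad y_2=(-\tfrac12,1),\quad y_{i+3}=-y_i\quad(i=0,1,2).\]

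\emph{Step 1: three families of arms.} Consider the following events.
\begin{itemize}
\item[(a)] A black path and a white path go from $\partial\Lambda_r(x)$ to two given short intervals $I_{\rm b}$ and $I_{\rm w}$ of $\partial\Lambda_\rho(x)$, and have fences there.
\item[(b)] For $0\le i\le5$, an arm $\lambda_i$ joins a given short interval of $\partial C$ near $sy_i$ to a given short interval of $\partial D$ near $\ell y_i$, with fences at both ends. It is black for even $i$ and white for odd $i$.
\item[(c)] A black arm and a white arm join $\partial\Lambda_R(x)$ to given short intervals near the midpoints of the right and left sides of $\Lambda_{20\ell}(x)$ respectively, and have fences there.
\end{itemize}
Each boundary is covered by a bounded number of short intervals. So, by the definition of $\LG(x,\rho)$ and the pigeonhole principle, we can choose the intervals in (a) so that this event has probability at least $c$. By the first part of Lemma~\ref{lem::separation}, we can choose the other intervals so that (b) and (c) have probabilities at least $c\,\pi_6(s,\ell)$ and $c\,\pi_2(20\ell,R)$. The chosen intervals come from separated arms, so the regions which can contain their fences are disjoint and at mutual distances comparable to the radius. The three events involve disjoint sets of sites and are independent.

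\emph{Step 2: corridors.} In units of $\ell$, let $\Gamma_{\rm w}$ and $\Gamma_{\rm b}$ be the polygonal lines
\begin{align*}
\Gamma_{\rm w}&:\ y_1\to(\tfrac12,3)\to(7,3)\to(7,-3)\to(\tfrac12,-3)\to y_5,\\
\Gamma_{\rm b}&:\ y_2\to(-\tfrac12,4)\to(8,4)\to(8,-4)\to(-\tfrac12,-4)\to y_4.
\end{align*}
In these units $Z\cup\Lambda_{2\rho}(x)\subset[\frac72,\frac{11}2]\times[-\frac32,\frac32]$, which lies in the region between $D$ and $\Gamma_{\rm w}$. We ask for the following connections along thin corridors.
\begin{itemize}
\item A white path along $\Gamma_{\rm w}$ joins the outer fences of $\lambda_1$ and $\lambda_5$. A black path along $\Gamma_{\rm b}$ joins those of $\lambda_2$ and $\lambda_4$.
\item Inside $C$, a white path joins the inner fences of $\lambda_1$ and $\lambda_3$. A black path joins those of $\lambda_4$ and $\lambda_0$.
\item In the region between $D$ and $\Gamma_{\rm w}$, and outside $\Lambda_\rho(x)$, a black path joins the outer fence of $\lambda_0$ to the fence at $I_{\rm b}$. A white path joins the path along $\Gamma_{\rm w}$ to the fence at $I_{\rm w}$.
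\item A black path goes to the right from the path along $\Gamma_{\rm b}$ to the black fence in (c). A white path goes to the left from the outer fence of $\lambda_3$ to the white fence in (c).
\end{itemize}
The region in the third item is doubly connected, and each of its two corridors joins the two boundary components. They can therefore be drawn disjointly for any positions of $I_{\rm b}$ and $I_{\rm w}$. All corridors can be chosen with bounded ratio of length to width, and away from the corridors and fence regions of the other color.

Let $V$ consist of the sites in the two annuli of (b) and (c). Let $V^+$ (resp.\ $V^-$) consist of the remaining sites outside $\Lambda_\rho(x)$ which lie in the black (resp.\ white) corridors and fence regions. By Lemma~\ref{lem::fkg}, the event $\LH$ that (a), (b), (c) and all the connections occur satisfies
\begin{equation}\label{eqn::glued}
\PP[\LH]\ge c_1\,\pi_6(s,\ell)\,\pi_2(20\ell,R),
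\end{equation}
where $c_1>0$ depends only on $p$.

\emph{Step 3: consequences of $\LH$.} A black path goes from $\partial\Lambda_r(x)$ through $I_{\rm b}$, $\lambda_0$, $\lambda_4$ and $\Gamma_{\rm b}$ to $\partial\Lambda_R(x)$. A white path does so through $I_{\rm w}$, $\Gamma_{\rm w}$, $\lambda_1$ and $\lambda_3$. So $\LA_2(x;r,R)$ occurs. The first part of (S1) and (S2) hold by construction.

To check (S3), extract a self-avoiding path $\omega$ from $z_5$ to $z_1$ from the union of $\lambda_5$, $\lambda_1$, their outer fences and the path along $\Gamma_{\rm w}$. Outside $C$, a black path joins $z_4$ to $\partial Q$. Hence the base of $\omega$ is the arc which does not contain $z_4$, and it contains $z_0$. The connected set $Z\cup\Lambda_\rho(x)$ avoids $\omega$ and is joined to $z_0$ by a black path outside $C$. So it lies in the pocket of $\omega$. Define $\beta$ in the same way from $\lambda_4$, $\lambda_2$ and $\Gamma_{\rm b}$. Outside $C$, a white path joins $z_3$ to $\partial Q$, so the base of $\beta$ is the arc which does not contain $z_3$. This proves (S3).

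\emph{Step 4: removing eight arms.} By Step 3,
\[\LH\setminus\LS(Q)\subset\LA_8(o;s,Ms)\cap\LA_6(o;2Ms,\ell)\cap\LA_2(x;20\ell,R).\]
These three events are independent of each other and of the colors in $\Lambda_\rho(x)$. Since $\alpha_8-\alpha_6=7/3>2$, Lemma~\ref{lem::arms} gives
\[\PP[\LH\setminus\LS(Q)]\lesssim\frac{\pi_8(s,Ms)}{\pi_6(s,2Ms)}\,\pi_6(s,\ell)\,\pi_2(20\ell,R)\lesssim M^{-2}\,\pi_6(s,\ell)\,\pi_2(20\ell,R).\]
Choose $M$ so that this is at most half of the right side of \eqref{eqn::glued}. The lemma follows with $c_0=c_1/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop::decay}]
Order the blocks by increasing level. Let $\rho_j$ be the side length of $Q^j$ divided by $80$, and write
\[\LA=\LA_2(x;r,R),\quad \LF_j=\LF(x,\rho_j),\quad\LG_j=\LG(x,\rho_j),\quad\LS_j=\LS(Q^j).\]
Since $\rho_{j+1}\ge L\rho_j$, we have $\LS_j\in\LF_{j+1}$ for $j<N$. Let $\PP^*=\PP[\,\cdot\mid\LA]$. This is the law $\PP$ weighted by the martingale $\PP[\LA\mid\LF(x,\rho)]/\PP[\LA]$, indexed by $\rho$. Call $j$ \emph{good} if $\LG_j$ occurs, and \emph{bad} otherwise.

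We first bound the number of bad indices. Fix a nonempty $J\subset\{1,\dots,N\}$, and remove from $[r,R]$ the intervals $(\rho_j/4,2\rho_j)$ with $j\in J$. On $\LA$, each of the annuli given by the remaining intervals has two arms. These events and the events $\LG_j$ with $j\in J$ are independent. By \eqref{eqn::qm}, there is an absolute constant $A$ such that
\begin{equation}\label{eqn::bad}
\PP^*[\text{all }j\in J\text{ are bad}]\le(Ap)^{|J|}.
\end{equation}
We fix $p=1/(16A)$, and then $M$ and $c_0$ by Lemma~\ref{lem::gluing}. A union bound over $J$ gives
\begin{equation}\label{eqn::manybad}
\PP^*[\text{at least }N/2\text{ indices are bad}]\le 2^N16^{-N/2}=2^{-N}.
\end{equation}

Next, we have $\PP[\LA\mid\LF_j]\le\pi_2(2\rho_j,R)$, and $\LA_2(x;r,\rho_j)$ holds $\PP^*$-almost surely. Apply Lemma~\ref{lem::gluing} to $Q^j$. On $\LG_j$ it gives
\[\PP^*[\LS_j\mid\LF_j]=\frac{\PP[\LA\cap\LS_j\mid\LF_j]}{\PP[\LA\mid\LF_j]}\ge c_0\,\pi_6(s,\ell)\ge 2L^{-3}.\]
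The last inequality holds for large $L$, because $\ell/s=L/20$ and $\alpha_6<3$. Conditioning successively on $\LF_N,\dots,\LF_1$, we obtain
\[\E^*\Big[\prod_{j=1}^N\one_{\LS_j^c}\,(1-2L^{-3})^{-\one_{\LG_j}}\Big]\le1.\]
Therefore
\[\PP^*[\text{no }\LS_j\text{ occurs and at least }N/2\text{ indices are good}]\le(1-2L^{-3})^{N/2}\le(1-L^{-3})^N.\]
Adding \eqref{eqn::manybad} proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{prop::block}}\label{subsec::block}

\begin{proof}[Proof of Proposition \ref{prop::block}]
Run $\Tr(Q,e)$ for all entrances $e$, and consider all the recursive calls. Say that a block $q\subset Q$ of level $0$ is \emph{used} if either some call is made on $q$, or some probe reads the boundary of a block $Q'\supset q$ with $q\cap\partial Q'\neq\emptyset$. Every site of $U(Q)$ belongs to a used block. Choose $q$ uniformly, independently of the colors. Then
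\begin{equation}\label{eqn::used}
\E|U(Q)|\le 4s_K^2\,\PP[q\text{ is used}].
\end{equation}
Let $x$ be the center of $q$, and let $q=Q_0\subset Q_1\subset\dots\subset Q_K=Q$ be the blocks containing it. The position of $Q_{k-1}$ in $Q_k$ is called the $k$-th \emph{digit}. The digits are independent and uniform.

\emph{Step 1: events attached to a chain of calls.} For $1\le k\le K$, let $o_k$ be the center of $Q_k$ and set
\[\LH_k=\{Q_{k-1}\subset P(Q_k)\}\cap\LA_6(o_k;2Ms_{k-1},s_k/20).\]
For $0\le a\le b\le K$, let $t$ be the largest $k\in(a,b]$ such that $Q_{k-1}\cap\partial Q_k=\emptyset$, with $t=a$ if there is none. Let
\[J=\{k: a<k\le t-2,\ Q_{k-1}\subset Z(Q_k)\}.\]
If $t\ge a+2$, define
\[\LH_{a,b}=\LA_2(x;2s_a,s_{t-1})\setminus\bigcup_{k\in J}\LS(Q_k),\]
and note that $Q_a\subset\Lambda_{s_a}(x)$ and $\Lambda_{s_{t-1}}(x)\subset Q_b$. Otherwise, let $\LH_{a,b}$ be the sure event.

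Suppose that a call on $Q_b$ leads to a call on $Q_a$ through ordinary calls only. Then an interface joins $\partial Q_b$ to $Q_a$. By Lemma~\ref{lem::shield}, no $\LS(Q_k)$ with $k\in J$ occurs. So $\LH_{a,b}$ occurs. Suppose instead that $Q_{k-1}$ is one of the sub-blocks examined by a probe in $Q_k$. Then $\LH_k$ occurs by Lemma~\ref{lem::correct}.

Now let $q$ be used, and let $k_1<\dots<k_m$ be the levels of the probes in a chain of calls responsible for this, where $m\ge0$. With $k_0=0$ and $k_{m+1}=K+1$, the event
\begin{equation}\label{eqn::chain}
\bigcap_{i=0}^m\LH_{k_i,k_{i+1}-1}\ \cap\ \bigcap_{i=1}^m\LH_{k_i}
\end{equation}
occurs. This includes the case where the chain ends with the reading of $\partial Q_{k_1-1}$. Indeed, $q$ then meets this boundary, so $t=0$ for the pair $(0,k_1-1)$ and $\LH_{0,k_1-1}$ is the sure event.

Given $q$, the event $\LH_{a,b}$ depends only on the sites of $Q_b\setminus Q_a$, since $Q_a\subset Z(Q_k)$ for $k\in J$. The event $\LH_k$ depends only on the sites of $Q_k\setminus Q_{k-1}$. Hence the events in \eqref{eqn::chain} are conditionally independent given $q$.

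\emph{Step 2: the weight of a run of ordinary calls.} By Proposition~\ref{prop::decay} and Lemma~\ref{lem::arms}, with $\alpha_2<1/3$,
\begin{equation}\label{eqn::run}
\PP[\LH_{a,b}\mid q]\lesssim(1-L^{-3})^{|J|}\,L^{(b-t+1)/3}\,\pi_2(s_a,s_b).
\end{equation}
This also holds when $t\le a+1$, since the right side is then bounded below by a constant. The right side depends only on the digits with index in $(a,b]$.

We have $\PP[b-t=j]\le(4/L)^j$. Given $t$, each $k\in(a,t-2]$ belongs to $J$ independently with probability $1/200$. Put $\theta=1-L^{-3}/200$. For large $L$, the expectation of the right side of \eqref{eqn::run} is at most
\begin{equation}\label{eqn::runmean}
\pi_2(s_a,s_b)\sum_{j\ge0}(4/L)^jL^{(j+1)/3}\theta^{\,b-a-j-2}\lesssim L^{1/3}\,\theta^{\,b-a}\,\pi_2(s_a,s_b).
\end{equation}

\emph{Step 3: the weight of a probe.} Since $\alpha_6>17/6$ and $M$ is an absolute constant,
\[\PP[\LH_k\mid q]\lesssim L^{-17/6}\,\one\{Q_{k-1}\subset P(Q_k)\}.\]
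The right side depends only on the $k$-th digit. Its expectation is
\begin{equation}\label{eqn::probemean}
4M^2L^{-2-17/6}\lesssim L^{-9/2}\,\pi_2(s_{k-1},s_k).
\end{equation}

\emph{Step 4: summation.} The bounds for the different events in \eqref{eqn::chain} involve disjoint sets of digits. We may therefore multiply \eqref{eqn::runmean} and \eqref{eqn::probemean}. The lengths $b-a$ of the $m+1$ runs add up to $K-m$, and the two-arm probabilities combine by $2m$ applications of \eqref{eqn::qm}. So, for an absolute constant $A'$, the probability of \eqref{eqn::chain} is at most
\[A'L^{1/3}\,\big(A'L^{-25/6}\big)^m\,\theta^{K-m}\,\pi_2(s_0,s_K).\]
Fix $L$ large enough for the previous steps and so that $A'L^{-25/6}\le L^{-4}$. Summing over the subsets $\{k_1,\dots,k_m\}$ of $\{1,\dots,K\}$, we get
\[\PP[q\text{ is used}]\le A'L^{1/3}\,\big(\theta+L^{-4}\big)^K\,\pi_2(s_0,s_K).\]
Since $L>200$, we have $\theta+L^{-4}<1$. Choose $\eps\in(0,1/20]$ with $\theta+L^{-4}\le L^{-2\eps}$. By \eqref{eqn::exponents}, $\pi_2(s_0,s_K)=O(s_K^{-1/4+\eps})$. Hence $\PP[q\text{ is used}]=O(s_K^{-1/4-\eps})$, and \eqref{eqn::used} completes the proof.
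\end{proof}

From now on $L$ and $\eps$ are fixed. A block is \emph{maximal} if it is contained in $R_n$ and is not contained in a larger block inside $R_n$. The maximal blocks have disjoint interiors, and they cover all the triangles of $R_n$ except some within distance $L$ of $\partial R_n$.

\begin{proof}[Proof of Theorem \ref{thm::cost}]
Take $u=0$. Read the vertices of the uncovered triangles and the boundaries of the maximal blocks, and call $\Tr$ on every entrance of every maximal block. By concatenation, this gives the entrance and the exit of every strand of $R_n$. Two sites of $\partial R_n$ are joined by a monochromatic path if and only if no strand separates them, so the algorithm determines all these connections.

A maximal block of level $k$ lies within distance $s_{k+1}$ of $\partial R_n$, so there are $O(n/s_k)$ of them. By Proposition~\ref{prop::block}, the cost is
\[O(n)+\sum_{k:\,s_k\le n}O\big((n/s_k)\,s_k^{7/4-\eps}\big)=O\big(n^{7/4-\eps}\big).\qedhere\]
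\end{proof}

%%%%%
\section{Proof of Theorem \ref{thm::revealment}}\label{sec::revealment}
%%%%%
The algorithm of Theorem~\ref{thm::cost} reads some sites with probability one. To avoid this, we shift the blocks at random and use $\Tr$ to follow the two exploration paths of \cite{SS}.

Fix $k_*$ with $s_{k_*}>n$. Choose $u$ uniformly in $\{0,\dots,s_{k_*}-1\}^2$, and independently choose $y$ uniformly in $\{0,\dots,n\}$. Surround $R_n$ with a layer of auxiliary sites, the boundary of $[-1,n+1]^2$, and count the four corners as part of the left and right columns. Color the top and bottom rows white and the right column black.
\begin{itemize}
\item For the first path, color $\{-1\}\times[y+1,n+1]$ black and the rest of the left column white. Follow the interface from the edge between $(-1,y)$ and $(-1,y+1)$, until it enters a triangle with a vertex in the top row or in the right column. It reaches the right column if and only if a black path in $R_n$ joins $\{0\}\times[y,n]$ to the right side.
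\item For the second path, exchange the two colors on the left column. Follow the interface from the same edge, until it enters a triangle with a vertex in the bottom row or in the right column. This decides whether a black path in $R_n$ joins $\{0\}\times[0,y]$ to the right side.
\end{itemize}
Together, the two paths decide the crossing event. Our algorithm follows each of them triangle by triangle, except that whenever the path enters a maximal block, it calls $\Tr$ to find the exit. The second path has black on its right, so for this path we run $\Tr$ with the two colors exchanged. By Lemma~\ref{lem::correct}, the algorithm is always correct.

\begin{proof}[Proof of Theorem \ref{thm::revealment}]
We bound the probability that a site $v\in R_n$ is read while the first path is followed. The argument for the second path is the same. Set
\[d=\max\{L,\operatorname{dist}(v,\partial R_n)\}.\]
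Let $\LE_{\rm out}$ be the event that the path, including its skipped parts, enters a triangle with a vertex in $\Lambda_d(v)$. This event depends only on $y$ and on the colors outside $\Lambda_d(v)$.

\emph{If $v$ is read, then $\LE_{\rm out}$ occurs.} If no probe is involved in the reading, then $v$ belongs to a triangle or to a block of level $0$ which the path visits, and $d\ge L$. Otherwise, consider the probe of highest level in the chain of calls, made in a block $Q\subset R_n$. It is triggered by a piece of the path, which visits the square $C$ of that block. Since $v\in P(Q)$, the path passes within distance $2Ms\le\ell$ of $v$, whereas $d\ge9\ell$.

\emph{The probability of $\LE_{\rm out}$.} The sites on the two sides of the path form a black path and a white path. Before the last step, the only auxiliary sites that they can contain belong to the two monochromatic boundary arcs which meet at the starting edge. Let $h$ be the distance from $v$ to $(-1,y)$. The square $\Lambda_{h-1}(v)$ meets at most one of these arcs. So, if $h\ge10d$, then on $\LE_{\rm out}$ there is a monochromatic path in $R_n$ from $\Lambda_{d+1}(v)$ to $\partial\Lambda_{h-2}(v)$. Around a point of $\partial R_n$ nearest to $v$, this gives a half-plane arm from radius $3d$ to radius $h/2$. By Lemma~\ref{lem::arms},
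\[\PP[\LE_{\rm out}\mid y]=O\big((d/h)^{3/10}\big),\]
and this bound is trivial if $h<10d$. Since $h\ge\max\{1,|v_2-y|\}$, where $v_2$ is the second coordinate of $v$, averaging over $y$ gives
\begin{equation}\label{eqn::out}
\PP[\LE_{\rm out}]=O\big((d/n)^{3/10}\big).
\end{equation}
If $\operatorname{dist}(v,\partial R_n)<L$, this is already $O(n^{-1/4-\eps})$, because $1/4+\eps\le3/10$.

\emph{The contribution of $\Lambda_d(v)$.} Assume now that $d=\operatorname{dist}(v,\partial R_n)$, and let $K\ge0$ be the largest integer with $s_K\le d$. Every block of level $K$ containing $v$ lies in $\Lambda_d(v)\subset R_n$, and hence in a maximal block. So $v$ can be read only during a call on one of these blocks of level $K$, or when a probe reads the boundary of a block of level at least $K$. Thus, if $v$ is read, the event
\[\LE_{\rm in}=\{v\in U(Q)\cup\partial Q\text{ for some block }Q\text{ of level }K\}\]
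occurs. It depends only on $u$ and on the colors in $\Lambda_d(v)$, so it is independent of $\LE_{\rm out}$. The shift $u$ is uniform modulo $s_K$. By translation invariance and Proposition~\ref{prop::block}, for any fixed block $Q$ of level $K$,
\begin{equation}\label{eqn::in}
\PP[\LE_{\rm in}]\le s_K^{-2}\big(\E|U(Q)|+4s_K\big)=O\big(d^{-1/4-\eps}\big).
\end{equation}
We multiply \eqref{eqn::out} and \eqref{eqn::in}. Since $d\le n$ and $1/4+\eps\le3/10$,
\[\PP[v\text{ is read}]=O\big((d/n)^{3/10}\,d^{-1/4-\eps}\big)=O\big(n^{-1/4-\eps}\big),\]
uniformly in $v$.
\end{proof}

\end{document}
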